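\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\title{On the kernel of the double divergence and approximation by tame automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Div}{\mathsf{Div}}
\newcommand{\der}{\mathrm{Der}}
\newcommand{\sder}{\mathrm{SDer}}
\newcommand{\derlie}{\der^{(1)}_{\mathrm{Lie}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\hA}{\widehat{A}}
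\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\tg}{\tilde{g}}

\begin{document}

\begin{abstract}
For $A$ the free associative algebra of rank $n\geq 7$ over a field of characteristic zero, the Lie algebra of positive derivations with vanishing double divergence is shown to be generated in degree one. The double divergence is surjective as soon as $n\geq 2$. Hence, for the associative operad, the sequence that Powell proved to be exact up to torsion is exact in each rank $n\geq 7$, with no restriction on the degree.

It follows that every automorphism of $A$ is a limit of tame automorphisms. This is the noncommutative analogue of Anick's approximation theorem. In these ranks, it answers the associative case of a question of Shestakov and Umirbaev.
\end{abstract}

\maketitle

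\section{Introduction}

For $K$ a field of characteristic zero and $V$ the vector space with basis $x_1,\ldots,x_n$, let $A=K\langle x_1,\ldots,x_n\rangle$ be the tensor algebra of $V$, with augmentation ideal $A_+$. The double divergence of Alekseev, Kawazumi, Kuno and Naef \cite{AKKN} is a $1$-cocycle
\[
\Div:\der^+(A)\rightarrow |A|\otimes|A|,
\]
where $\der^+(A)$ is the Lie algebra of derivations that raise word length and $|A|=A/[A,A]$. It is the associative counterpart of Satoh's trace map for the free Lie algebra \cite{Satoh}.

Powell \cite{Powell} defined such a cocycle for every reduced operad. For binary operads, he used it to describe, after stabilization, the sub Lie algebra generated in degree one. In the associative case, writing $\derlie(A)$ for this subalgebra and $|A_+|$ for the positive part of $|A|$, his sequence is
\begin{equation}\label{eqn:powell}
0\rightarrow \derlie(A)\rightarrow \der^+(A)\rightarrow |A_+|\otimes|A_+|\rightarrow 0 .
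\end{equation}
He showed that the cokernel on the right dies when one generator is adjoined to $A$, and that the middle homology dies when four are adjoined. The related results of Morita, Sakasai and Suzuki \cite{MSS} and of Dotsenko \cite{Dotsenko} are also stable: they apply in degrees bounded linearly by $n$. These arguments need spare generators, which are not available when $n$ is fixed and the degree is large.

That is the case treated here. Let $\sder^+(A)$ denote the kernel of $\Div$.

\begin{THM}[Theorems \ref{thm:surj} and \ref{thm:generation}]\label{THM:main}
\
\begin{enumerate}
\item For $n\geq 2$, the double divergence is surjective in every positive degree.
\item For $n\geq 7$, the Lie algebra $\sder^+(A)$ is generated by its elements of degree one.
\end{enumerate}
\end{THM}

In particular, no stabilization is required in \eqref{eqn:powell}:

\begin{THM}[Corollary \ref{cor:exact}]\label{THM:exact}
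For $n\geq 7$, the sequence \eqref{eqn:powell} is exact.
\end{THM}

The main reason for working in a fixed rank is the study of automorphisms. An automorphism of $A$ is {\em tame} if it is a composite of affine automorphisms and of automorphisms that add to one generator a polynomial in the others. Not every automorphism is tame: Umirbaev \cite{Umirbaev} proved this in rank three. For polynomial algebras in characteristic zero, Anick \cite{Anick} showed that every automorphism is nevertheless a limit of tame ones for the power series topology. Bryant and Drensky \cite{BD2} proved the same for free metabelian Lie algebras of rank at least four. Shestakov and Umirbaev ask whether it holds for free associative and free Poisson algebras of rank $n\geq 3$ \cite[Problem 1]{SU}. Stable results cannot settle this, since all degrees have to be handled in the same rank.

\begin{THM}[Theorem \ref{thm:approx}]\label{THM:approx}
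Let $n\geq 7$. For every automorphism $\alpha$ of $K\langle x_1,\ldots,x_n\rangle$ and every $k\in\mathbb{N}$, there is a tame automorphism $\tau$ such that $\alpha(x_i)$ and $\tau(x_i)$ agree in degrees at most $k$, for all $i$.
\end{THM}

Theorem \ref{thm:approx} also identifies the formal automorphisms that are limits of polynomial ones: the divergence is the only obstruction.

The proof of Theorem \ref{THM:main} uses a power $x_1^r$, occurring inside a derivation, in place of a spare generator. When such a derivation is written in terms of brackets, the error terms contain a factor
\[
\sum_{s+t=r}x_1^s\,p\,x_1^t=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}(x_1+\varepsilon p)^{r+1},\qquad p\in A_+ .
\]
Up to a change of coordinates, they therefore contain a longer power, and this permits a descending induction on $r$. Polarizing a power in this way is an idea familiar from the proof of the Nagata--Higman theorem \cite{Higman}. The changes of coordinates must preserve the divergence, and enough of these are supplied by the first part of Theorem \ref{THM:main}. They also reduce the identities needed in the induction to identities in at most five variables, to which the stable methods apply.

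Theorem \ref{THM:approx} is not proved here in ranks $3\leq n\leq 6$. The method does not apply as it stands to the Lie and Poisson operads (see Remark \ref{rem:lie}).

\subsection{Organization of the paper}
Section \ref{sect:div} recalls the double divergence and Section \ref{sect:surj} proves that it is surjective. Section \ref{sect:lifts} introduces the module that measures the failure of generation in degree one, together with the notion of a lift. Section \ref{sect:marked} constructs lifts using double derivations. The induction is carried out in Section \ref{sect:induction} and applied to automorphisms in Section \ref{sect:approx}.

\subsection{Standard notation}
\begin{itemize}
\item[-] For a graded space $X$, the component of degree $k$ is $X_k$ and the completion is $\widehat X=\prod_k X_k$. The notation $X_{>k}$ has the evident meaning.
\item[-] The class of $w\in A$ in $|A|$ is written $|w|$. The classes of cyclic words, including the empty word, form a basis of $|A|$.
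\item[-] $w\partial_i$ is the derivation that sends $x_i$ to $w$ and the other generators to zero. For $w\in A_{k+1}$, it has degree $k$.
\item[-] $[D,E]=DE-ED$. An automorphism $h$ acts on derivations by $h\cdot D=hDh^{-1}$.
\end{itemize}

\section{The double divergence}\label{sect:div}

This Section fixes the notation for the divergence and describes its behaviour under a change of coordinates.

\begin{nota}
Write $\g=\der^+(A)=\bigoplus_{k\geq1}\g_k$ and $M=|A|\otimes|A|$, graded by total length. Derivations of $A$ act on $M$ by the Leibniz rule.
\end{nota}

For a word $w$, the double divergence is given by
\[
\Div(w\partial_i)=\sum_{w=ux_iv}|u|\otimes|v|.
\]
It preserves the degree and commutes with the action of $\GL(V)$. By \cite[Proposition 3.1]{AKKN} (see also \cite[Theorem 1]{Powell}), it satisfies
\begin{equation}\label{eqn:cocycle}
\Div[D,E]=D\cdot\Div E-E\cdot\Div D .
\end{equation}
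Thus $\s:=\sder^+(A)$ is a graded sub Lie algebra of $\g$ that is stable under $\GL(V)$.

\begin{defn}
Let $H=\exp(\widehat\s)\rtimes\GL(V)$, a closed subgroup of the group of continuous automorphisms of $\hA$. For $\rho\leq n$, let $H_\rho\subset H$ be the subgroup that fixes each of $x_1,\ldots,x_\rho$.
\end{defn}

\begin{lem}\label{lem:coordinates}
For a continuous automorphism $\alpha$ of $\hA$, there is $j(\alpha)\in\widehat M$ such that
\[
\Div(\alpha\cdot\xi)=\alpha(\Div\,\xi)-(\alpha\cdot\xi)\cdot j(\alpha)
\]
for every continuous derivation $\xi$ preserving $\hA_+$. For $\alpha\in H$, one can take $j(\alpha)=0$, so that $\Div$ is $H$-equivariant.
\end{lem}

\begin{proof}
Write $\alpha=\exp(D)\lambda$, with $D\in\widehat\g$ and $\lambda\in\GL(V)$. Since $\Div$ commutes with $\lambda$, we may suppose that $\lambda=1$. By \eqref{eqn:cocycle}, $\xi\mapsto(\Div\,\xi,\xi)$ is a morphism of Lie algebras to the semi-direct product of $\widehat M$ with the derivations. It therefore intertwines conjugation by $\exp D$ and conjugation by $\exp(\Div D,D)=(j(\alpha),\alpha)$, where
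\[
j(\alpha)=\sum_{l\geq0}\frac{D^l\cdot\Div D}{(l+1)!}.
\]
This gives the formula, with $j(\alpha)=0$ if $D\in\widehat\s$.
\end{proof}

\section{Surjectivity and transitivity}\label{sect:surj}

The purpose of this Section is to show that the divergence of any derivation can be cancelled by changing its values on two of the generators.

\begin{thm}\label{thm:surj}
Let $n\geq2$ and $k\geq1$. Every element of $M_k$ is the divergence of a derivation of degree $k$ that annihilates $x_1,\ldots,x_{n-2}$.
\end{thm}

\begin{proof}
Write $y=x_{n-1}$ and $z=x_n$, and let $\mathfrak h\subset\g$ be the graded subspace of derivations that annihilate $x_1,\ldots,x_{n-2}$. Suppose that a non-zero linear form $\chi$ on $M_k$ vanishes on $\Div(\mathfrak h_k)$. Extend $\chi$ to $\widehat M$ by zero in the other degrees, so that it vanishes on $\Div(\widehat{\mathfrak h})$.

Let $r$ be the largest integer such that $\chi(|u|\otimes|a^r|)$ or $\chi(|a^r|\otimes|u|)$ is non-zero for some $u\in\hA$ and $a\in\hA_+$. One has $1\leq r\leq k$. The derivative of $|(a+\varepsilon p)^{r+1}|$ at $\varepsilon=0$ is $(r+1)|pa^r|$. Hence the maximality of $r$ gives
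\begin{equation}\label{eqn:maximal}
\chi(|u|\otimes|pa^r|)=\chi(|pa^r|\otimes|u|)=0\qquad\text{for all }u\in\hA,\ a,p\in\hA_+ .
\end{equation}

Suppose that $\chi(|u|\otimes|a^r|)\neq0$; the other case follows by reversing words. This expression is polynomial in $a$, so we may assume that the coefficient of $y$ in $a$ is non-zero. There is then an automorphism $\alpha$ of $\hA$ that sends $y$ to $a$ and fixes the other generators. Set
\[
\xi_0=\alpha^{-1}(u)\,z\,y^r\,\partial_n,\qquad \xi=\alpha\cdot\xi_0\in\widehat{\mathfrak h}.
\]
By Lemma \ref{lem:coordinates}, $\Div\,\xi=\alpha(\Div\,\xi_0)-\xi\cdot j(\alpha)$.

The first term is the sum of $|u|\otimes|a^r|$ and of terms $|u'|\otimes|u''za^r|$. The image of $\xi$ lies in the closed ideal generated by $za^r$, so each term of $\xi\cdot j(\alpha)$ has a tensor factor $|pa^r|$ with $p\in\hA_+$. By \eqref{eqn:maximal}, it follows that
\[
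\chi(|u|\otimes|a^r|)=\chi(\Div\,\xi)=0,
\]
a contradiction.
\end{proof}

\begin{cor}\label{cor:transitive}
Let $\rho\leq n-2$.
\begin{enumerate}
\item For $k\geq1$ and $f_1,\ldots,f_\rho\in A_{k+1}$, there is $D\in\s_k$ such that $D(x_i)=f_i$ for $i\leq\rho$.
\item For $k\geq 1$ and $a_i\in x_i+\hA_{>k}$, $i\leq\rho$, there is $h\in\exp(\widehat\s_{\geq k})$ such that $h(x_i)=a_i$ for $i\leq\rho$.
\item The group $H$ acts transitively on the $\rho$-tuples of elements of $\hA_+$ whose linear parts are linearly independent.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), subtract from $\sum f_i\partial_i$ the derivation with the same divergence given by Theorem \ref{thm:surj}. Statement (2) follows from (1) by successive approximation, and (3) follows from (2) using $\GL(V)$.
\end{proof}

\section{The obstruction module and lifts}\label{sect:lifts}

This Section introduces the module whose vanishing is to be proved, and shows that it cannot be detected by expressions in few variables. Generation in degree one is a statement about the ranks of linear maps defined over $\mathbb{Q}$, so that the following is no restriction.

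\begin{hyp}
In Sections \ref{sect:lifts} to \ref{sect:induction}, $K=\mathbb{C}$, $n\geq7$ and an integer $N\geq1$ is fixed.
\end{hyp}

\begin{defn}
Set
\[
\cN=\g/(\s_1+[\s,\s]+\g_{>N}),\qquad \cM=M_{\geq1}/M_{>N}.
\]
Let $\pi:\widehat\g\rightarrow\cN$ be the projection and let $\cK$ be the kernel of the induced map $\Div:\cN\rightarrow\cM$.
\end{defn}

Thus $\cK$ is the part of $\s/[\s,\s]$ in degrees $2,\ldots,N$. The spaces $\cN$, $\cM$ and $\cK$ are finite-dimensional $H$-modules and the maps between them are equivariant. The action is through a rational representation of the algebraic group $\overline H$, the image of $H$ in $\mathrm{Aut}(A/A_{>N+1})$.

\subsection{Two spare generators}
The next result is the stable input. It is a variant of Powell's torsion bound \cite{Powell} and uses commutators of the same kind as those in \cite{Satoh,Powell}. A proof is included because only brackets of elements of $\s$ are allowed here.

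\begin{prop}\label{prop:spare}
Let $y,z$ be two distinct generators. An element of $\cK$ that is fixed by all rescalings of $y$ and of $z$ is zero.
\end{prop}

\begin{proof}
Such an element lifts to an element of $\s$ with the same invariance. It therefore suffices to show that an invariant $D\in\s_k$, $k\geq2$, lies in $[\s,\s]$. Write $\equiv$ for congruence modulo $[\s,\s]$.

Let $B\subset A$ be generated by the other $n-2$ generators and let $B^e=B\otimes B^{\mathrm{op}}$ act on $A$ by $(u\otimes v)\cdot f=ufv$. For $p\in B^e$, put
\[
Y(p)=(p\cdot y)\partial_y,\qquad Z(p)=(p\cdot z)\partial_z.
\]
The invariance means that $D$ is a sum of such terms and of terms $w\partial_i$, with $w$ and $x_i$ in $B$.

For a word $w=x_aw'$ in $B_{k+1}$, the derivations $w'\partial_y$ and $x_ay\,\partial_i-\delta_{ai}\,zy\,\partial_z$ lie in $\s$. Their bracket is
\[
w\partial_i-\sum_{w'=ux_iv}u\,x_ay\,v\,\partial_y-\delta_{ai}\,zw'\partial_z .
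\]
Hence $D$ is congruent to a sum of terms $Y(p)$ and $Z(p)$.

For monomials $p,q\in B^e$ of positive degree, $[(p\cdot z)\partial_y,(q\cdot y)\partial_z]=Z(qp)-Y(pq)$, so that
\begin{equation}\label{eqn:YZ}
Y(pq)\equiv Z(qp).
\end{equation}
If $k\geq3$, a monomial of degree $k$ is a product $p_1p_2p_3$ of monomials of positive degree, and
\[
Y(p_1p_2p_3)\equiv Z(p_2p_3p_1)\equiv Y(p_3p_1p_2)\equiv Z(p_1p_2p_3).
\]
If $k=2$, choose a generator $t\in B$ that occurs in neither $p$ nor $q$. Applying \eqref{eqn:YZ} to the pairs $(y,t)$ and $(t,z)$ gives $Y(pq)\equiv(qp\cdot t)\partial_t\equiv Z(pq)$.

In both cases $Y\equiv Z$ in degree $k$, so that $Y(pq)\equiv Y(qp)$ by \eqref{eqn:YZ}, and $D\equiv Y(p)$ for some $p\in B^e_k$. The divergence of $Y(p)$ is the class of $p$ in $B^e/[B^e,B^e]=|B|\otimes|B|\subset M$. Since this vanishes, $p$ is a combination of commutators of monomials of positive degree. Thus $D\equiv0$.
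\end{proof}

\subsection{Natural maps}

\begin{defn}
A {\em natural map} in $\rho$ variables is an $H$-equivariant map from $(\hA_+)^\rho$ to $\cN$ or to $\cM$ that factors through a polynomial map on $(A_+/A_{>l})^\rho$, for some $l$. A {\em lift} of a natural map $g$ with values in $\cM$ is a natural map $\tg$ with values in $\cN$ such that $\Div\circ\tg=g$.
\end{defn}

A variable in which a map is linear may also be allowed to range over $\hA=K\oplus\hA_+$; this amounts to giving two natural maps. New natural maps are obtained from a given one by substituting products for the variables and by differentiating in the direction of a further variable.

By Corollary \ref{cor:transitive}, for $\rho\leq5$ the $H$-orbit of $(x_1,\ldots,x_\rho)$ is Zariski dense in each $(A_+/A_{>l})^\rho$. A natural map in at most five variables is therefore determined by its value at this point.

\begin{lem}\label{lem:unique}
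A natural map in at most five variables with values in $\cK$ is zero. In particular, a natural map in at most five variables has at most one lift.
\end{lem}

\begin{proof}
The value at $(x_1,\ldots,x_\rho)$ is fixed by the rescalings of $x_6$ and $x_7$, so it is zero by Proposition \ref{prop:spare}.
\end{proof}

\begin{lem}\label{lem:exist}
Let $\nu\in\cN$ be fixed by $H_5$. Suppose that, for $i\leq5$, rescaling $x_i$ by $t$ multiplies $\nu$ by $t^{d_i}$. Then there is a natural map $F$ in five variables with $F(x_1,\ldots,x_5)=\nu$, and it is homogeneous of degree $d_i$ in the $i$th variable.
\end{lem}

\begin{proof}
Let $\Omega\subset(A_+/A_{>N+1})^5$ be the open set of tuples with independent linear parts. By Corollary \ref{cor:transitive}, $\Omega$ is the $\overline H$-orbit of $(x_1,\ldots,x_5)$ and the stabilizer of this point is the image of $H_5$. Hence $h(x_1,\ldots,x_5)\mapsto h\nu$ is a morphism of varieties $\Omega\rightarrow\cN$. The complement of $\Omega$ has codimension $n-4\geq2$, so this morphism extends to a polynomial map, which is equivariant. Homogeneity follows on multiplying $h$ on the right by a diagonal matrix.
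\end{proof}

\section{Double derivations and marked words}\label{sect:marked}

This Section considers derivations whose values contain a distinguished subword. The subword is first replaced by a new symbol $\bullet$; this gives the double derivations of \cite{VdB}.

\begin{defn}
Let $\DD$ be the span of the derivations $u\bullet v\,\partial_i$ of $A\langle\bullet\rangle$, for words $u,v$ in $A$ and $1\leq i\leq n$, graded by the total length of $u$ and $v$. For $\Theta\in\DD$ and $f\in A$, write
\[
\Theta(f)=\Theta(f)'\bullet\Theta(f)'',
\]
leaving the summation implicit. For $w\in A$, let $\Theta_w$ be the derivation of $A$ given by $\Theta_w(f)=\Theta(f)'\,w\,\Theta(f)''$.
\end{defn}

The divergence of $\Theta$, computed in $A\langle\bullet\rangle$, has the form
\begin{equation}\label{eqn:divTheta}
\Div\,\Theta=\sum|\bullet q_1|\otimes|z_1|+\sum|z_2|\otimes|\bullet q_2|,\qquad q_1,q_2,z_1,z_2\in A.
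\end{equation}
The space of such expressions is identified with two copies of $A\otimes|A|$. Separating the occurrences of $x_i$ in $uwv$ that lie in $w$ from the others gives
\begin{equation}\label{eqn:subst}
\Div\,\Theta_w=(\Div\,\Theta)|_{\bullet=w}+|\Theta(w)'|\otimes|\Theta(w)''| .
\end{equation}

The group $H$ acts on $\widehat\DD$ by conjugation, fixing $\bullet$. The maps $\Theta\mapsto\Div\,\Theta$, $(\Theta,f)\mapsto\Theta(f)$ and $(\Theta,w)\mapsto\Theta_w$ are equivariant. For the first, this is Lemma \ref{lem:coordinates} applied to $A\langle\bullet\rangle$.

\begin{defn}
Let $\bS\subset\DD$ be the kernel of the map
\[
\delta:\Theta\mapsto\big(\Div\,\Theta,\ \Theta(x_1),\ \Theta(x_2),\ \Theta(x_3)\big).
\]
For $m\geq1$, let $(P_m)$ be the statement
\[
\pi(\Theta_{x_1^mx_2})=0\qquad\text{for all }\Theta\in\bS .
\]
\end{defn}

Each component of $\delta$ is homogeneous and $H_3$-equivariant. By \eqref{eqn:subst}, $\Theta_w$ has zero divergence if $\Theta\in\bS$ and $w$ is a word in $x_1,x_2,x_3$. The statement $(P_m)$ holds for $m>N$, for reasons of degree.

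\begin{nota}
The {\em models} are the following elements of $\DD$, for $u\in\{1,x_4\}$ and $v\in\{1,x_5\}$:
\[
\bullet\, u\,x_6\,v\,\partial_6,\qquad u\,x_6\bullet v\,\partial_6,\qquad u\bullet v\,\partial_j\quad(j=1,2,3).
\]
For each model, $\delta$ has a single non-zero component. It is $|\bullet u|\otimes|v|$, $|u|\otimes|\bullet v|$ and $u\bullet v$ respectively.
\end{nota}

\begin{lem}\label{lem:models}
\
\begin{enumerate}
\item If $\Theta$ is a model and $h\in H_5$, then $h\cdot\Theta-\Theta\in\widehat\bS$.
\item For each $l$, the space $\DD/\DD_{>l}$ is spanned by the image of $\bS$ and the $H_3$-translates of the models.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement holds because $H_5$ fixes $\delta(\Theta)$. For the second, the $H_3$-orbit of $(x_4,x_5)$ is dense in each $(A_+/A_{>l})^2$, by Corollary \ref{cor:transitive}. The translates of the images of the models thus span the target of $\delta$, modulo terms of arbitrarily high degree. Since the components of $\delta$ are homogeneous, the result follows.
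\end{proof}

\begin{nota}
For fixed $m\geq1$ and $a\in\hA_+$, define natural maps with values in $\cM$ by
\begin{align*}
g_1(a,p,z)&=|a^mp|\otimes|z| && (p\in\hA,\ z\in\hA),\\
g_2(a,p,z)&=|z|\otimes|a^mp| && (p\in\hA_+,\ z\in\hA),\\
g_3(a,p,p')&=\sum_{s+t=m-1}|a^sp|\otimes|a^tp'| && (p\in\hA,\ p'\in\hA_+).
\end{align*}
\end{nota}

\begin{prop}\label{prop:lifts}
Suppose that $(P_m)$ holds. Then $g_1,g_2,g_3$ have lifts $\tg_1,\tg_2,\tg_3$. These are linear in their last two variables and homogeneous in $a$, of degrees $m$, $m$ and $m-1$ respectively. Moreover, $\tg_1$ and $\tg_2$ depend on $z$ only through $|z|$.
\end{prop}

\begin{proof}
For a model $\Theta$, Lemma \ref{lem:models} and $(P_m)$ show that $\nu=\pi(\Theta_{x_1^mx_2})$ is fixed by $H_5$, so that Lemma \ref{lem:exist} applies to $\nu$. For the models
\[
u\bullet v\,\partial_2,\qquad u\,x_6\bullet\partial_6,\qquad u\bullet\partial_1,
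\]
the divergence of $\nu$ is $g_1(x_1,u,v)$, $g_2(x_1,x_2,u)$ and $g_3(x_1,u,x_2)$ respectively. The resulting natural maps are independent of the variables in which they have degree zero and linear in those in which they have degree one. They are therefore the required lifts.

For the last statement, apply Lemma \ref{lem:unique} to $\tg_\kappa(a,p,zz')-\tg_\kappa(a,p,z'z)$, for $\kappa\in\{1,2\}$.
\end{proof}

\begin{prop}\label{prop:formula}
Suppose that $(P_m)$ holds. For $a,b\in\hA_+$ and $\Theta\in\DD$, with the notation of \eqref{eqn:divTheta},
\begin{equation}\label{eqn:formula}
\begin{split}
\pi(\Theta_{a^mb})={}&\sum\tg_1(a,bq_1,z_1)+\sum\tg_2(a,bq_2,z_2)\\
&+\tg_3\big(a,\Theta(a)',b\,\Theta(a)''\big)+\tg_1\big(a,\Theta(b)',\Theta(b)''\big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
Let $\Delta(a,b,\Theta)$ be the difference of the two sides. It is polynomial in $(a,b)$, linear in $\Theta$ and $H$-equivariant, and it vanishes when $\Theta$ has sufficiently high degree. By the Leibniz rule,
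\[
\Theta(a^mb)=\sum_{s+t=m-1}a^s\Theta(a)a^tb+a^m\Theta(b).
\]
Hence \eqref{eqn:subst} shows that both sides have the same divergence, so that $\Delta$ takes values in $\cK$.

By density, it suffices to show that the $H_3$-equivariant map $\Delta(x_1,x_2,-)$ is zero. For $\Theta\in\bS$, the left hand side of \eqref{eqn:formula} vanishes by $(P_m)$, and each term on the right vanishes because $\delta(\Theta)=0$. A model is fixed by the rescalings of $x_6$ and $x_7$, so its image is zero by Proposition \ref{prop:spare}. Lemma \ref{lem:models} completes the proof.
\end{proof}

\section{The descending induction}\label{sect:induction}

This Section proves that $(P_{r+1})$ implies $(P_r)$ and deduces the main result.

\subsection{The error terms}
Fix $r\geq1$ and suppose that $(P_{r+1})$ holds. The lifts below are those of Proposition \ref{prop:lifts} for $m=r+1$.

\begin{nota}
For $p,p'\in A_+$, $z\in A$ and $\kappa\in\{1,2\}$, set
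\[
\{p\}=\sum_{s+t=r}x_1^s\,p\,x_1^t,\qquad
L_\kappa(p,p',z)=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\tg_\kappa(x_1+\varepsilon p,p',z),\qquad
C(p,p')=\tg_3(x_1,p,p').
\]
\end{nota}

\begin{lem}\label{lem:polarized}
\
\begin{enumerate}
\item $L_\kappa(p,p',z)$ is symmetric in $p,p'$ and depends on $z$ only through $|z|$.
\item Let $b\in\{x_2,x_3\}$ and $i\geq4$. For words $u,v,p$, where $p$ begins with $x_2$ or $x_3$,
\[
\pi(u\{p\}bv\,\partial_i)=\sum_{v=v_1x_iv_2}L_1(p,bv_1u,v_2)+\sum_{u=u_1x_iu_2}L_2(p,bvu_2,u_1)+\sum_{p=p_1x_ip_2}C(p_1u,bvp_2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider the natural map in the four variables $a,p,p',z$ given by
\[
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\Big(\tg_\kappa(a+\varepsilon p,p',z)-\tg_\kappa(a+\varepsilon p',p,z)\Big).
\]
It takes values in $\cK$, since $\sum_{s+t=r}|a^spa^tp'|$ is symmetric in $p$ and $p'$. By Lemma \ref{lem:unique} it is zero. Together with Proposition \ref{prop:lifts}, this proves (1).

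For (2), apply \eqref{eqn:formula} with $\Theta=u\bullet v\,\partial_i$ and $a=x_1+\varepsilon p$, and differentiate at $\varepsilon=0$. Here $\Theta(b)=0$ and
\[
\Theta(a)=\varepsilon\sum_{p=p_1x_ip_2}p_1u\bullet vp_2. \qedhere
\]
\end{proof}

Choose indices $c,d,e$ with $\{c,d\}=\{2,3\}$ and $e\in\{2,3\}$. Define a linear map $R$, from the span of the $u\bullet v\,\partial_i$ with $i\geq4$ to $\g$, by
\[
R(u\bullet v\,\partial_i)=\sum_{v=v'x_cv''}u\{x_ev'\}x_dv''\,\partial_i+\sum_{u=u'x_cu''}u'\{x_du''\}x_ev\,\partial_i .
\]

\begin{lem}\label{lem:error}
For $\Theta\in\bS$, one has $\pi(R(\Theta))=0$.
\end{lem}

\begin{proof}
Define a linear map $\Lambda$ on expressions of the form \eqref{eqn:divTheta} by setting, for words $q$ and $z$,
\begin{align*}
\Lambda(|\bullet q|\otimes|z|)&=\sum_{q=q'x_cq''}L_1(x_eq',x_dq'',z)+\sum_{z=z'x_cz''}C(x_eq,x_dz''z'),\\
\Lambda(|z|\otimes|\bullet q|)&=\sum_{q=q'x_cq''}L_2(x_eq',x_dq'',z)+\sum_{z=z'x_cz''}C(x_dz''z',x_eq).
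\end{align*}
Each sum is unchanged by a cyclic permutation of $z$, so that $\Lambda$ is well defined. It suffices to show that
\[
\pi(R(\Theta))=\Lambda(\Div\,\Theta)\qquad\text{for }\Theta=u\bullet v\,\partial_i,\ i\geq4 .
\]

Expand the left hand side by Lemma \ref{lem:polarized}(2). The operation $R$ neither creates nor removes a letter $x_i$. The terms are therefore indexed by an occurrence of $x_c$ and an occurrence of $x_i$ in $u\bullet v$. Group them according to the latter.

Suppose first that this occurrence is given by $v=v_1x_iz$. It contributes $|\bullet q|\otimes|z|$ to $\Div\,\Theta$, where $q=v_1u$. The corresponding terms are:
\[
\begin{array}{lll}
\text{occurrence of }x_c&\text{summand of }R(\Theta)&\text{term}\\[2pt]
v_1=v'x_cv''&u\{x_ev'\}x_dv''x_iz\,\partial_i&L_1(x_ev',\,x_dv''u,\,z)\\
u=u'x_cu''&u'\{x_du''\}x_ev_1x_iz\,\partial_i&L_1(x_du'',\,x_ev_1u',\,z)\\
z=z'x_cz''&u\{x_ev_1x_iz'\}x_dz''\,\partial_i&C(x_ev_1u,\,x_dz''z').
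\end{array}
\]
Using the symmetry of $L_1$ in the second row, their sum is $\Lambda(|\bullet q|\otimes|z|)$.

Otherwise the occurrence is given by $u=zx_iu_2$. It contributes $|z|\otimes|\bullet q|$, where $q=vu_2$, and the terms are:
\[
\begin{array}{lll}
\text{occurrence of }x_c&\text{summand of }R(\Theta)&\text{term}\\[2pt]
v=v'x_cv''&zx_iu_2\{x_ev'\}x_dv''\,\partial_i&L_2(x_ev',\,x_dv''u_2,\,z)\\
u_2=u'x_cu''&zx_iu'\{x_du''\}x_ev\,\partial_i&L_2(x_du'',\,x_evu',\,z)\\
z=z'x_cz''&z'\{x_dz''x_iu_2\}x_ev\,\partial_i&C(x_dz''z',\,x_evu_2).
\end{array}
\]
Using the symmetry of $L_2$, their sum is $\Lambda(|z|\otimes|\bullet q|)$.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
For $r\geq1$, $(P_{r+1})$ implies $(P_r)$.
\end{prop}

\begin{proof}
It suffices to consider homogeneous $\Theta\in\bS$. If $\Theta$ has degree zero, then $\Theta_{x_1^rx_2}$ is a combination of the derivations $x_1^rx_2\partial_i$, $i\geq4$. The class of each of these vanishes by Proposition \ref{prop:spare}.

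Suppose now that $\Theta$ has positive degree, and put $\nu_e=\pi(\Theta_{x_1^rx_e})$ for $e\in\{2,3\}$. Since $\Theta$ annihilates $x_1,x_2,x_3$, the bracket of $x_1^jx_d\partial_c$ with $\Theta_w$ is obtained by applying $x_1^jx_d\partial_c$ to the values of $\Theta_w$ on the generators. Hence
\begin{equation}\label{eqn:key}
\sum_{j=0}^r\big[\,x_1^jx_d\,\partial_c,\ \Theta_{x_1^{r-j}x_e}\big]=(r+1)\,\delta_{ce}\,\Theta_{x_1^rx_d}+R(\Theta).
\end{equation}
The first term on the right comes from the displayed letter $x_e$, and $R(\Theta)$ from the occurrences of $x_c$ in $\Theta$.

For $j\geq1$, both entries of the bracket lie in $\s$, so that the bracket is annihilated by $\pi$. The term $j=0$ gives $E_{dc}\,\nu_e$, where $E_{dc}$ denotes the action of $x_d\partial_c\in\mathfrak{gl}(V)$ on $\cN$. By Lemma \ref{lem:error}, equation \eqref{eqn:key} thus gives
\[
E_{23}\nu_3=(r+1)\nu_2,\qquad E_{32}\nu_2=(r+1)\nu_3,\qquad E_{23}\nu_2=E_{32}\nu_3=0 .
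\]
It follows that $T=[E_{23},E_{32}]$ acts on $\nu_2$ by $(r+1)^2$ and on $\nu_3$ by $-(r+1)^2$. Applying the relation $[T,E_{23}]=2E_{23}$ to $\nu_3$ gives
\[
2(r+1)^3\nu_2=2(r+1)\nu_2 .
\]
Since $r\geq1$, this forces $\nu_2=0$.
\end{proof}

\subsection{Generation in degree one}
The following results hold over any field $K$ of characteristic zero.

\begin{thm}\label{thm:generation}
For $n\geq7$, the Lie algebra $\s=\sder^+(A)$ is generated by $\s_1$.
\end{thm}

\begin{proof}
It suffices to take $K=\mathbb{C}$ and to show that $\cK=0$ for each $N$. Since $(P_m)$ holds for $m>N$, Proposition \ref{prop:step} shows that $(P_1)$ holds.

Take $m=1$ in Proposition \ref{prop:lifts}. Then $\tg_1$ is linear in $a$ and $\tg_3$ is independent of $a$. Define $\sigma:\cM\rightarrow\cN$ by
\[
\sigma(|a|\otimes|z|)=\tg_1(a,1,z)\quad(a\in A_+,\ z\in A),\qquad
\sigma(1\otimes|z|)=\tg_3(x_1,1,z)\quad(z\in A_+).
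\]
By Lemma \ref{lem:unique}, these expressions vanish when $a$ or $z$ is a commutator. Hence $\sigma$ is well defined, and it is an $H$-equivariant section of $\Div$. The same Lemma then gives $\tg_\kappa=\sigma\circ g_\kappa$ for $\kappa=1,2,3$.

Formula \eqref{eqn:formula} now shows that $\pi(\Theta_{ab})$ lies in the image of $\sigma$, for all $\Theta\in\DD$ and $a,b\in A_+$. The derivations $\Theta_{ab}$ span $\g$, so that $\sigma$ is surjective. Therefore $\cK=0$.
\end{proof}

\begin{cor}\label{cor:exact}
For $n\geq7$, the sequence \eqref{eqn:powell} is exact.
\end{cor}

\begin{proof}
Surjectivity on the right is given by Theorem \ref{thm:surj}. The subspace $M'=|A_+|\otimes1+1\otimes|A_+|$ is a $\g$-submodule of $M$ containing $\Div(\g_1)$. By \eqref{eqn:cocycle}, $\Div^{-1}(M')$ is a sub Lie algebra, so it contains $\derlie(A)$.

Conversely, $\s\subset\derlie(A)$ by Theorem \ref{thm:generation}, so it remains to show that $\Div$ maps $\derlie(A)$ onto $M'$. This is clear in degree one. For a word $w$ of length at least two, Corollary \ref{cor:transitive} gives $D\in\s$ with $D(x_1)=w$. Then
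\[
\Div[D,x_1x_2\partial_2]=|w|\otimes1,\qquad \Div[D,x_2x_1\partial_2]=1\otimes|w|. \qedhere
\]
\end{proof}

\begin{rem}\label{rem:lie}
Associativity is used through the fact that $\{p\}$ is a derivative of a power, for every subword $p$. For the Lie operad, the analogue of $p$ is a path in a tree. This is an element of the enveloping algebra, and a change of coordinates of the free Lie algebra cannot move $x_1$ in such a direction. The argument therefore says nothing about the kernel of Satoh's trace in large degrees.
\end{rem}

\section{Approximation by tame automorphisms}\label{sect:approx}

This Section deduces Theorem \ref{THM:approx}, following the scheme used by Anick \cite{Anick} and by Bryant and Drensky \cite{BD2}. Here $K$ is any field of characteristic zero.

For $k\geq1$, let $G_k$ be the group of continuous automorphisms of $\hA$ that are the identity modulo $\hA_{>k}$. The {\em leading term} of $\alpha\in G_k$ is the derivation $D\in\g_k$ such that $\alpha(x_i)\equiv x_i+D(x_i)$ modulo $\hA_{>k+1}$. This defines a homomorphism $G_k\rightarrow\g_k$ with kernel $G_{k+1}$, and group commutators are sent to Lie brackets.

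The following is known (see \cite{BD1} and \cite[Section 3]{SU}); the short proof is recalled.

\begin{lem}\label{lem:jacobian}
If $\alpha\in G_k$ restricts to an automorphism of $A$, then its leading term $D$ lies in $\s_k$.
\end{lem}

\begin{proof}
We may suppose that $K$ is algebraically closed. By substitution, $\alpha$ acts bijectively on $n$-tuples of block matrices $\left(\begin{smallmatrix}X_i&Z_i\\0&Y_i\end{smallmatrix}\right)$ with blocks of size $l$. For fixed $X$ and $Y$, it acts on the tuple $Z$ by an invertible linear map $J(X,Y)$. The polynomial $\det J(X,Y)$ has no zero, so it is constant.

Write $\Div D=\sum|u|\otimes|v|$. The component of degree $k$ of $\det J(X,Y)$ is $\sum\mathrm{tr}\,u(X)\,\mathrm{tr}\,v(Y)$, which must therefore vanish. For $l$ large, the traces of the distinct cyclic words of length at most $k$ are linearly independent functions on tuples of $l\times l$ matrices \cite{Procesi}. Hence $\Div D=0$.
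\end{proof}

\begin{nota}
Let $\Gamma$ be the group of tame automorphisms generated by $\GL(V)$ and by the automorphism $\exp(x_1x_2\partial_3)$, which sends $x_3$ to $x_3+x_1x_2$ and fixes the other generators.
\end{nota}

\begin{thm}\label{thm:approx}
Let $n\geq7$.
\begin{enumerate}
\item The closure of $\Gamma$ in the group of continuous automorphisms of $\hA$ is $H=\exp(\widehat\s)\rtimes\GL(V)$.
\item Every automorphism of $A$ that preserves $A_+$ lies in $H$.
\item For every automorphism $\alpha$ of $A$ and every $k$, there is a tame automorphism $\tau$ such that $\alpha(x_i)-\tau(x_i)\in A_{>k}$ for all $i$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathfrak l_k\subset\g_k$ be the additive group of leading terms of elements of $\Gamma\cap G_k$. It is stable under $\GL(V)$, and $[\mathfrak l_j,\mathfrak l_k]\subset\mathfrak l_{j+k}$. A scalar matrix $t$ acts on $\g_1$ as multiplication by $t$, so that $\mathfrak l_1$ is a subspace.

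The space $\s_1$ is the kernel of the two contractions $V^*\otimes V\otimes V\rightarrow V$. It is the sum of two irreducible representations of $\GL(V)$, generated by $(x_1x_2\pm x_2x_1)\partial_3$. Thus $\s_1\subset\mathfrak l_1$, and Theorem \ref{thm:generation} gives $\s_k\subset\mathfrak l_k$ for all $k$.

Let $\alpha$ be either an element of $H$ or an automorphism of $A$ preserving $A_+$. We construct $\gamma_k\in\Gamma$ such that $\gamma_k^{-1}\alpha\in G_k$, taking $\gamma_1$ to be the linear part of $\alpha$. Given $\gamma_k$, the leading term of $\gamma_k^{-1}\alpha$ lies in $\s_k$. In the first case this holds because $\Gamma\subset H$, and in the second by Lemma \ref{lem:jacobian}. It is therefore the leading term of some $\gamma\in\Gamma\cap G_k$, and one takes $\gamma_{k+1}=\gamma_k\gamma$. Hence $\alpha$ lies in the closure of $\Gamma$. Since $H$ is closed and contains $\Gamma$, this proves (1) and (2).

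For (3), write $\alpha(x_i)=c_i+\alpha_0(x_i)$, with $c_i\in K$ and $\alpha_0$ an automorphism preserving $A_+$. Choose $\gamma\in\Gamma$ that agrees with $\alpha_0$ modulo $A_{>k}$, and set $\tau(x_i)=c_i+\gamma(x_i)$.
\end{proof}

\begin{cor}
Let $n\geq7$ and $k\geq1$.
\begin{enumerate}
\item An automorphism of $A/A_{>k}$ lifts to an automorphism of $A$ if and only if it lies in the image of $H$. It then lifts to a tame automorphism.
\item Any $n-2$ elements of $A_+$ with linearly independent linear parts are congruent, modulo $A_{>k}$, to the images of $x_1,\ldots,x_{n-2}$ under a tame automorphism.
\item The leading terms in degree $k$ of the automorphisms of $A$, and those of the tame automorphisms, both form the space $\s_k$. Its dimension is $n^{k+2}-\sum_{i+j=k}c_ic_j$, where $c_i$ is the number of cyclic words of length $i$ in $n$ letters and $c_0=1$.
\end{enumerate}
\end{cor}

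\begin{proof}
Combine Theorem \ref{thm:approx} with Corollary \ref{cor:transitive} for (2), and with Theorem \ref{thm:surj} for (3).
\end{proof}

\end{document}
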